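# Langlands parameters of restricted variation for Kac–Moody modules

Claude

*Autonomous unpublished manuscript*

## Introduction

Beilinson conjectured in [B] that Kac–Moody modules of negative integral level decompose over the stack of de Rham local systems on the punctured disc. He proved this for tori. We prove, for every reductive group, the part of the conjecture that lies over local systems of restricted variation. The singularity may be irregular and ramified.

Let $k$ be algebraically closed of characteristic 0, $F=k((t))$, $O=k[[t]]$. Let $G$ be a connected reductive group, $H=G^\vee$ its dual, and $c$ an integral level below the critical one. The chiral Hecke algebra $\mathcal H^c$ is a vertex algebra with an $H$-action, whose invariants form the Kac–Moody vertex algebra. Its twists $\mathcal H^c_\phi$ by $H$-local systems $\phi$ on $\operatorname{Spec}F$ form a family over the moduli stack $\mathcal{LS}$. The conjecture says that global sections identify modules over this family with smooth $\mathfrak g(F)^c$-modules.

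For a semisimple local system $\sigma$, let $\mathcal{LS}_\sigma$ be the formal completion of $\mathcal{LS}$ along the local systems with semisimplification $\sigma$. Every $k$-point of $\mathcal{LS}$ lies in exactly one $\mathcal{LS}_\sigma$. This stack is the quotient of a formal affine scheme by a reductive group (2.6), so its $\mathcal O$-modules and their sections have an evident meaning.

Langlands parameters of Kac–Moody modules can be defined without $\mathcal H^c$. Let $L$ be the integrable vacuum algebra of level $\mathrm{crit}-c$. If $M$ has level $c$, then $M\otimes L$ has critical level, and the Feigin–Frenkel center spreads it over the opers on $\operatorname{Spec}F$. Say that $M$ has *type $\sigma$* if every oper in the support of $M\otimes L$ has semisimplification $\sigma$.

**Theorem.** *For every $G$, $c$ and $\sigma$ as above, the functor of global sections*
$$\Gamma:\{\mathcal H^c_{\mathcal{LS}_\sigma}\text{-modules}\}\to\{\mathfrak g(F)^c\text{-modules of type }\sigma\}$$
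*is an equivalence of categories.*

In particular, for every local system $\phi$ the $\operatorname{Aut}\phi$-equivariant $\mathcal H^c_\phi$-modules form a full subcategory of Kac–Moody modules, and different $\phi$ give different modules (4.4). These are the first two of the three assertions by which [B] explains the conjecture.

The proof rests on one observation: $\mathcal H^c\otimes L$ contains an $H$-valued matrix of commuting fields, inherited from the critical level. A twisted module is then an ordinary module together with a solution of a gauge equation. We adjoin that solution by flat descent. The main task is to extend the remaining vertex operators to the larger space. A vertex operator at $z$ makes a Hecke modification of the oper, and properness of the affine Grassmannian controls this modification as $z\to0$.

*Remarks.* (i) We do not prove the conjecture over all of $\mathcal{LS}$. Modules with continuous spectrum have no type, and for a torus we recover only the part of [B] 4.5 lying over $\mathcal{LS}_\sigma$. For any other group the global statement needs a new formulation. Indeed, the definition that [B] 4.4 uses for tori gives the zero category (4.6), so with that definition the conjecture is false.

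(ii) I know of no earlier proof of the theorem for a non-abelian $G$. Shapiro [S] states the case of trivial $\sigma$ as a conjecture, in a form that also involves $\mathcal D$-modules on affine flags, which we do not consider. Bogdanova [Bo] studies restricted variation on the punctured disc and outlines a spectral decomposition of loop group categories over it. Raskin [R2] treats categories over all of $\mathcal{LS}$. Modules twisted by connections are studied in [FL] and [I]. For the analogous problem with a finite group see [M].

(iii) Our main input is the "birth of opers" of Beilinson and Drinfeld [BD2]. Parameters at the critical level are those of Frenkel and Gaitsgory [FG]. Changing the level by an integrable module is the device behind translation functors, see [FM]. The normal forms in §2 are classical [BV], and frames imitate cleft Hopf–Galois extensions.

§1 sets up twisted modules. §2 describes $\mathcal{LS}_\sigma$ and proves an extension lemma for lattices. §3 proves the theorem for any framed vertex algebra, and §4 applies this to $\mathcal H^c$.

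## §1 Twists and frames

**1.1** Rings are commutative $k$-algebras. In §§1–3, $H$ is any connected reductive group. Fix an embedding $H\subset SL(V)$, and write elements of $H$ and $\mathfrak h$ as matrices.

Let $\mathcal C$ be the ind-scheme of connections $\partial_t+\nu$, so $\mathcal C(R)=\mathfrak h\otimes R((t))$. The gauge action of $H(F)$ is
$$\gamma\cdot\nu=\gamma\nu\gamma^{-1}-\gamma'\gamma^{-1},$$
and $\mathcal{LS}=\mathcal C/H(F)$.

An *$\mathcal O^!$-module* on an ind-affine ind-scheme $X$ is a discrete $\mathcal O(X)$-module. The *support* $S_m$ of a vector $m$ is the closed affine subscheme defined by its annihilator.

**1.2** Vertex algebras and modules may be super, and we omit the signs. No grading or finiteness is assumed. A *field* on $N$ is a linear map $N\to N((z))$. Pairwise local fields generate a vertex algebra of fields, and a field local with the generators is local with all its elements. A module structure on $N$ is a homomorphism to such an algebra [Li]. Commutative vertex algebras are differential rings.

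Let $J$ be the differential ring freely generated by $\mathcal O(H)$. A $J$-module is the same as an $\mathcal O^!$-module on $H(F)$. We write $\gamma(w)$ for the tautological matrix of fields on it.

Let $N_1,N_2$ be two such modules. A linear map $X:N_1\to N_2[[z_1^{\pm1},\dots,z_j^{\pm1}]]$ is *local with $\gamma$* if, for some $n$,
$$\prod_i(w-z_i)^n\,\big(\gamma(w)X-X\gamma(w)\big)=0 .$$

**Lemma.** *The kernel of such an $X$ is an $\mathcal O(H(F))$-submodule.*

*Proof.* If $Xv=0$, then $X\gamma(w)v$ is a Laurent series in $w$ killed by $\prod(w-z_i)^n$. Each $w-z_i$ is invertible in $k[z_i^{\pm1}]((w))$, so $X\gamma(w)v=0$. The coefficients of $\gamma(w)$ topologically generate $\mathcal O(H(F))$. $\square$

**1.3** Let $A$ be a vertex algebra with an algebraic $H$-action, and put $B=A^H$. For $\phi\in\mathcal C(R)$, let $\mathcal O_\phi=\mathcal O(H)\otimes R((t))$. We make it a differential ring by requiring the tautological point $e\in H(\mathcal O_\phi)$ to satisfy $e'=e\phi$. The group $H$ acts on $\mathcal O_\phi$ by left translations.

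The *twist* of $A$ is the vertex algebra $A_\phi=(A\otimes\mathcal O_\phi)^H$. It contains $B$ and $R((t))$, and
$$A_\phi\otimes_{R((t))}\mathcal O_\phi=A\otimes\mathcal O_\phi .$$
Gauge transformations identify the twists by equivalent connections.

An *$A_\phi$-module* is an $R$-module $N$ with an action of this vertex algebra, in which each $f\in R((t))$ acts as the field $f(z)$. In the language of [BD1] and [B], this is a chiral module supported at the puncture.

**1.4 Definition.** A *frame* in $A$ is an even $H$-equivariant homomorphism $J\to A$, where $H$ acts on $J$ by left translations.

Let $g$ be the image of the tautological matrix. Its entries commute with each other but need not be central. Put
$$\nu=g^{-1}g'\in\mathfrak h\otimes B .$$
The commuting fields $\nu(w)$ make every $B$-module an $\mathcal O^!$-module on $\mathcal C$. The matrix $\gamma=e^{-1}g$ has entries in $A_\phi$ and satisfies $\gamma\cdot\nu=\phi$.

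## §2 Slices and lattices

**2.1** Call $\sigma\in\mathcal C(k)$ *semisimple* if, after a substitution $t=u^d$, some $\beta\in H(k((u)))$ transforms $\sigma\,dt$ into $D\,du/u$ with $D\in\mathfrak t[u^{-1}]$. Here $\mathfrak t$ is the Lie algebra of a maximal torus of $H$. Objects over $k((u))$ are said to lie *upstairs* and carry a subscript $u$.

Let $D_0$ be the constant term of $D$. By enlarging $d$ and applying a cocharacter, we may remove the rational part of $D_0$. So we assume that for every character $\chi$ of the torus,
$$\chi(D_0)\in\mathbb Q\ \Longrightarrow\ \chi(D_0)=0. \tag{2.1.1}$$

Let $I$ be a vector space. The operator $u\partial_u+\chi(D)$ on $I((u))$ is bijective if $\chi(D)\ne0$. If $\chi(D)=0$, it kills the constants and is bijective on series without constant term.

Now let $W$ be a representation of $H$, and let $W^\sigma\subset W\otimes F$ be the space of horizontal sections. Taking $\mu_d$-invariants, we find that $\theta=t(\partial_t+\sigma)$ satisfies
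$$W\otimes I((t))=(W^\sigma\otimes I)\oplus\operatorname{Im}\theta,\qquad \theta\text{ is bijective on }\operatorname{Im}\theta. \tag{2.1.2}$$
It follows that the automorphism group upstairs is the centralizer $K_u$ of $D$ in $H$. Hence $K=\operatorname{Aut}\sigma=K_u^{\mu_d}$ is a reductive algebraic group, with Lie algebra $\mathfrak k=\mathfrak h^\sigma$.

Let $Z_n\subset\mathfrak k$ be the subscheme $x^n=0$. Then $Z=\bigcup Z_n$ is the formal completion of $\mathfrak k$ along its nilpotent cone. Put $\phi_x=\sigma+x/t$.

A connection over an algebraically closed extension of $k$ has *type $\sigma$* if it is isomorphic to some $\phi_x$ with $x\in Z$. By formal reduction theory [BV], every local system over $k$ has a type, unique up to isomorphism. This is its semisimplification.

Define
$$\mathcal T=Z\times H(F)\to\mathcal C,\qquad (x,\gamma)\mapsto\gamma^{-1}\cdot\phi_x .$$
The group $K$ acts along the fibers by $\kappa(x,\gamma)=(\kappa x\kappa^{-1},\kappa\gamma)$. Write $\mathcal T_\nu$ or $\mathcal T_S$ for the pull-back of $\mathcal T$ to a point $\nu\in\mathcal C(R)$ or a subscheme $S\subset\mathcal C$.

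**2.2 Lemma.** *(i) If $x,y\in Z(R)$ and $\gamma\cdot\phi_x=\phi_y$, then $\gamma\in K(R)$ and $y=\gamma x\gamma^{-1}$.*

*(ii) If $I\subset R$ is a nilpotent ideal and $\nu\in\mathcal C(R)$, then $\mathcal T_\nu(R)\to\mathcal T_\nu(R/I)$ is surjective.*

*Proof.* A nilpotent operator commuting with $\theta$ preserves (2.1.2). Adding it to $\theta$ does not destroy bijectivity on $\operatorname{Im}\theta$.

(i) In $\operatorname{End}V\otimes R((t))$ the hypothesis reads $\theta\gamma+y\gamma-\gamma x=0$. So $\theta\gamma=0$ and $y\gamma=\gamma x$.

(ii) We may assume $I^2=0$. Lift $x$ and $\gamma$ arbitrarily, which is possible since $H$ is smooth. This reduces us to the case $\nu\equiv\phi_x \pmod I$. By (2.1.2),
$$t(\nu-\phi_x)=(\theta+\operatorname{ad}x)\eta+y$$
with $\eta\in\mathfrak h\otimes I((t))$ and $y\in\mathfrak k\otimes I$. Then $(1+\eta)\cdot\nu=\phi_{x+y}$. $\square$

**2.3** Let $r$ be the degree of $D$ in $u^{-1}$. Let $\Sigma_n(R)$ consist of the connection forms upstairs that, étale locally on $\operatorname{Spec}R$, are $H(R[[u]])$-equivalent to $(D+x)\,du/u$ with $x\in Z_{n,u}$.

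**Lemma.** *$\Sigma_n$ is a closed subscheme of $u^{-r}\mathfrak h[[u]]\,du/u$, defined by finitely many equations.*

*Proof.* We use induction on $r$, for all $H$ at once. Let $s$ be the coefficient of $u^{-r}$ in $D$, and let $H_1$ be its centralizer.

Let $r=0$. By (2.1.1), $j+\operatorname{ad}(s+x)$ is invertible for $j\ge1$. By successive approximation, any form with residue $s+x$ is therefore equivalent to $(s+x)\,du/u$. So $\Sigma_n$ is the preimage of $\operatorname{Ad}H\,(s+Z_{n,u})$ under the residue map.

This orbit is a closed subscheme of $\mathfrak h$. Indeed, let $\mathcal N_1$ be the nilpotent cone of $\mathfrak h_1$. The map $H\times^{H_1}\mathfrak h_1\to\mathfrak h$ is étale along $H\times^{H_1}(s+\mathcal N_1)$, and sends that subset bijectively onto a fiber of the adjoint quotient. So it identifies the two formal completions.

Let $r>0$. The forms whose leading coefficient is conjugate to $s$ make up a closed subscheme. Take one with leading coefficient $s$. Since $\operatorname{ad}s$ is invertible on $[s,\mathfrak h]$, there is a unique product
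$$\cdots\exp(u^2\eta_2)\exp(u\eta_1),\qquad\eta_j\in[s,\mathfrak h],$$
that makes the form $\mathfrak h_1$-valued. Such products represent the cosets of the first congruence subgroup of $H_1$ in that of $H$.

Our closed subscheme is therefore $H(k[[u]])\times^{H_1(k[[u]])}Y$, where $Y$ consists of the $\mathfrak h_1$-valued forms with leading coefficient $s$. Inside it, $\Sigma_n$ is associated with the translate by $su^{-r}du/u$ of the analogous scheme for $H_1$ and $D-su^{-r}$. Each coefficient of the reduced form depends on finitely many of the original coefficients, so the induction goes through. $\square$

**2.4** Let $p\in R[u]$ be monic and divisible by $u$. For an $R$-algebra $R'$ put $\widehat{R'}=\varprojlim R'[u]/p^j$. Let $\nu$ be a connection form over $\widehat R[1/p]$, and fix $n$.

A *good extension* of $\nu$ over $R'$ is an $H$-bundle on $\operatorname{Spec}\widehat{R'}$, trivialized where $p\neq0$, with the following property. In local trivializations over $\widehat{R'}$, the connection form lies in $u^{-r}\mathfrak h\otimes\widehat{R'}\,du/u$, and its expansion at $u=0$ lies in $\Sigma_n$.

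For $\sigma=0$, $d=n=1$ and $p=u$, a good extension is just an extension on which the connection is regular.

**Lemma.** *A good extension is unique if it exists. There is an increasing sequence of finitely presented closed subschemes of $\operatorname{Spec}R$ such that a good extension exists over $R'$ exactly when $\operatorname{Spec}R'$ maps to one of them. In particular, if one exists over some $R'\supset R$, then one exists over $R$.*

*Proof.* Bundles trivialized off $p=0$ are classified by the Beilinson–Drinfeld Grassmannian. It is an increasing union of projective $R$-schemes of finite presentation ([BD2] §5.3). On each of these the connection form has bounded poles. So, by 2.3, the good extensions form a closed subscheme of finite presentation in it.

Consider points of a geometric fiber of this subscheme with values in a local Artinian ring. The completion splits into discs around the zeros of $p$. At $u=0$, two good extensions differ by a gauge transformation between normal forms. This is constant, by 2.2(i) applied upstairs. At any other zero, both extensions have horizontal trivializations, and these differ by a constant.

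Thus every geometric fiber is empty or a reduced point. Our subscheme therefore maps to $\operatorname{Spec}R$ by a proper monomorphism, which is a closed immersion. $\square$

**2.5** Let $p=t$, or let $p=t(t-z)$, where $z\in R$ and $R$ is $z$-adically complete. View $p$ as a polynomial in $u$. In both cases $\widehat R=R[[u]]$.

**Lemma.** *Suppose that $\nu\in\mathfrak h\otimes R[[t]][1/p]$ has a good extension upstairs. Then there are an open and closed subscheme $U\subset\operatorname{Spec}R$, a $K$-torsor $\operatorname{Spec}R'\to U$, and a $K$-equivariant pair*
$$x\in Z(R'),\qquad\gamma\in H(R'[[t]][1/p]),\qquad\text{with}\quad\gamma\cdot\nu=\phi_x .$$
*The set $U$ contains every point at which $t=0$ is a simple zero of $p$ and the expansion of $\nu$ there has type $\sigma$.*

*Proof.* Consider trivializations $\gamma_u$ of the extension in which the connection is $(D+x)\,du/u$. By 2.2(i) they form a $K_u$-torsor over $\operatorname{Spec}R$.

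For $\zeta\in\mu_d$, the element $c_\zeta=\beta\,\zeta^*(\beta)^{-1}$ transforms $\zeta^*D\,du/u$ into $D\,du/u$. In a weight basis, each entry $a$ of $c_\zeta$ satisfies an equation
$$u\partial_ua=\big(\chi_2(\zeta^*D)-\chi_1(D)\big)a .$$
If $a\ne0$, the bracket must be an integer, hence zero by (2.1.1). So $c_\zeta$ is constant.

It follows that $\Sigma_n$ is $\mu_d$-stable. By uniqueness, the good extension is $\mu_d$-equivariant. Thus $\mu_d$ acts on our torsor by $\gamma_u\mapsto c_\zeta\,\zeta^*\gamma_u$.

Locally this action is given by a 1-cocycle of $\mu_d$ in $K_u$. The first cohomology of $\mu_d$ with coefficients in a vector space vanishes. So the $K_u$-orbits on the scheme of cocycles are open, and the orbit maps are smooth. Hence the fixed scheme of the torsor is a $K$-torsor over an open and closed subscheme $U$, and is empty elsewhere.

On the fixed scheme put $\gamma=\beta^{-1}\gamma_u$. It is $\mu_d$-invariant, so it is defined over $R'[[t]][1/p]$. Finally, at a point of the stated kind, an isomorphism with some $\phi_x$ gives a fixed point of the torsor, by 2.2(i). $\square$

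**2.6 Proposition.** *(i) For $\nu\in\mathcal C(R)$ the following are equivalent:*

*(a) all geometric fibers of $\nu$ have type $\sigma$;*

*(b) $\mathcal T_\nu$ has a point over some ring $R_1\supset R$;*

*(c) $\mathcal T_\nu$ is a $K$-torsor over $\operatorname{Spec}R$.*

*Thus the formal completion $\mathcal{LS}_\sigma$ equals $Z/K$.*

*(ii) Say that an $\mathcal O^!$-module on $\mathcal C$ has type $\sigma$ if the support of each vector satisfies (i). Then $N\mapsto N^K$ is an equivalence from $K$-equivariant $\mathcal O^!$-modules on $\mathcal T$ to modules of type $\sigma$. Denote its inverse by $M\mapsto\widetilde M$. Every $\mathcal O(\mathcal C)$-linear map from $M$ to an $\mathcal O^!$-module on $\mathcal T$ extends uniquely to an $\mathcal O(\mathcal T)$-linear map from $\widetilde M$.*

*Proof.* (i) Clearly (c) implies (a) and (b). We apply 2.4 and 2.5 with $p=t$.

Assume (b). A good extension exists over $R_1$, hence over $R$. The set $U$ of 2.5 contains the dense image of $\operatorname{Spec}R_1$, so it is all of $\operatorname{Spec}R$. The torsor of 2.5 maps equivariantly to $\mathcal T_\nu$, and this map is an isomorphism by 2.2(i). This proves (c).

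Assume (a). As $n$ varies, the subschemes of 2.4 form a directed family of constructible sets covering $\operatorname{Spec}R$. The constructible topology is quasi-compact, so one of them is the whole space. Its ideal $I$ is finitely generated, hence nilpotent. By 2.5, $\mathcal T_\nu$ has a point over an étale cover of $R/I$. Lift the cover to $R$, and lift the point by 2.2(ii). This proves (b).

(ii) The closed affine subschemes $S\subset\mathcal C$ satisfying (a) form a directed family. By (b), every closed affine subscheme of $\mathcal T$ maps into one of them. Let $M_S$ be the set of vectors supported on $S$, and put
$$\widetilde M=\bigcup_S\ \mathcal O(\mathcal T_S)\otimes_{\mathcal O(S)}M_S .$$
Both assertions follow from descent along the torsors $\mathcal T_S\to S$. $\square$

*Remark.* Take $\sigma=0$, so that $K=H$ and $H(F)=\{0\}\times H(F)\subset\mathcal T$. We see that an $H$-equivariant $\mathcal O^!$-module $N$ on $H(F)$ equals $\widetilde{N^H}$. Moreover, over the support in $\mathcal C$ of any vector of $N^H$, the tautological connection has a regular extension. This is 2.4 with $n=1$.

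## §3 Colliding points

In this section $A$ is a framed vertex algebra, and $B$, $g$, $\nu$, $\gamma$ are as in 1.4.

**3.1 Proposition.** *(i) $A$ is generated by $B$ and $g$. Let $\mathcal E$ be a vertex algebra with homomorphisms $\psi:B\to\mathcal E$ and $J\to\mathcal E$. Suppose that the image $g_{\mathcal E}$ of the tautological matrix satisfies $g_{\mathcal E}^{-1}g_{\mathcal E}'=\psi(\nu)$. Then $\psi$ extends uniquely to a homomorphism $A\to\mathcal E$ sending $g$ to $g_{\mathcal E}$.*

*(ii) $A_\phi$ is generated by $B$, $R((t))$ and $\gamma$. An $A_\phi$-module is the same as an $R$-module with $R$-linear actions of $B$ and $J$, such that $\gamma(z)$ is local with the fields of $B$ and $\gamma(z)\cdot\nu(z)=\phi(z)$.*

*Proof.* (i) The fields $g(w)$ make $A$ an equivariant $\mathcal O^!$-module on $H(F)$. By the remark in 2.6, $A=\widetilde B$. This proves generation. It also extends $\psi$ to an $\mathcal O(H(F))$-linear map $\Psi:A\to\mathcal E$.

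For $b\in B$, the map $\Psi Y(b,z)-Y(\psi b,z)\Psi$ is local with the tautological matrix and kills $B$. So it vanishes, by 1.2. The elements $a$ satisfying $\Psi Y(a,z)=Y(\Psi a,z)\Psi$ form a subalgebra. It contains $B$ and $g$, so it is $A$.

(ii) By (i), $A\otimes\mathcal O_\phi$ is generated by $B$, $\gamma$ and $\mathcal O_\phi$. Taking $H$-invariants gives the first assertion. By 1.4, every $A_\phi$-module carries the stated data.

Conversely, given such data, let $\mathcal E$ be the algebra of fields generated by $B$, $\gamma(z)$ and $R((z))$. Put $\mathcal E_1=\mathcal E\otimes_{R((t))}\mathcal O_\phi$. The matrix $g_1=e\gamma$ in $\mathcal E_1$ satisfies $g_1^{-1}g_1'=\nu$. So (i) gives a homomorphism $A\to\mathcal E_1$, which is $H$-equivariant by uniqueness. Extend it to $A\otimes\mathcal O_\phi$ and take invariants. We get the required homomorphism $A_\phi\to\mathcal E$. $\square$

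**3.2** Take $R=\mathcal O(\mathfrak k)$ and $\phi=\phi_x$, where $x$ is the tautological point. The group $K$ acts on $A_\phi$ and fixes $B$.

An *$A_{\mathcal{LS}_\sigma}$-module* is an $A_\phi$-module $N$ with a compatible algebraic $K$-action, such that each vector is supported on some $Z_n$. Its space of *global sections* is the $B$-module $\Gamma(N)=N^K$. These definitions do not use the frame.

By 3.1(ii), such an $N$ is the same as a $K$-equivariant $\mathcal O^!$-module on $\mathcal T$ with a $B$-action satisfying three conditions:

- it commutes with $K$ and $\mathcal O(Z)$;
- its fields are local with $\gamma$;
- it induces the given action of $\mathcal O(\mathcal C)$.

Since $N^K$ generates $N$ over $\mathcal O(\mathcal T)$, Lemma 1.2 gives the following principle.

$$\text{If } X \text{ is local with } \gamma, \text{ commutes with } \mathcal O(Z) \text{ and kills } N^K, \text{ then } X=0. \tag{3.2.1}$$

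**3.3 Proposition.** *Let $M$ be a $B$-module.*

*(i) The vectors of type $\sigma$ form a $B$-submodule of $M$.*

*(ii) If $M$ has type $\sigma$, then for each $b\in B$ the field $b(z)$ extends to a field on $\widetilde M$ that commutes with $K$ and $\mathcal O(Z)$ and is local with $\gamma$.*

*Proof.* Fix $b$ and a closed affine subscheme $S\subset\mathcal C$ satisfying 2.6(i). Let $S_b\subset\mathcal C$ be the support of $b$. Choose $q$ such that the tautological connection has a pole of order at most $q$ on both $S$ and $S_b$.

(a) *A connection with two poles.* Put $\Theta(w)=w^q(w-z)^q\nu(w)$, acting coefficientwise on $M((z))$. Let
$$Q=\{v\in M((z)):\ \Theta(w)v\in M[[w]]((z))\}.$$
By locality, $Q$ contains $b_1(z)m$ whenever $b_1\in\mathcal O(\mathcal C)b$ and $m\in M_S$.

The coefficients of $\Theta(w)$ are commuting operators that preserve $Q$ and $Q\cap M[[z]]$. So $Q$ is a module over the $z$-adic completion $\mathcal R_0$ of the polynomial ring in $z$ and these coefficients.

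Let $\mathcal R$ be the quotient of $\mathcal R_0$ by the common annihilator of the vectors $b(z)m$, $m\in M_S$. This ideal is closed, and it contains $f$ whenever it contains $zf$. So $\mathcal R$ is $z$-adically complete and $\mathcal R\subset\mathcal R[1/z]$. Let $Q_1\subset Q$ be the $\mathcal R[1/z]$-module generated by these vectors.

With $p=t(t-z)$ we obtain a connection
$$\boldsymbol\nu=\Theta(t)/p^q\in\mathfrak h\otimes\mathcal R[[t]][1/p].$$

(b) *The points are apart.* After inverting $z$, we can expand $\boldsymbol\nu$ at $t=0$ and at $t=z$. This gives two points $\nu_0,\nu_z\in\mathcal C(\mathcal R[1/z])$. For $f\in\mathcal O(\mathcal C)$ and $m\in M_S$ we claim that
$$f(\nu_0)\,b(z)m=b(z)\,fm,\qquad f(\nu_z)\,b(z)m=(fb)(z)\,m. \tag{3.3.1}$$
For linear $f$, these follow from locality and associativity:
$$\Theta(w)b(z)m=w^q(w-z)^q\,b(z)\nu(w)m,$$
$$\Theta(z+y)b(z)m=(z+y)^qy^q\,Y(\nu(y)b,z)m .$$
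The same identities hold in the $\mathcal R_0$-module $Q$ with $fb$ and $fm$ in place of $b$ and $m$. So (3.3.1) follows by induction on the degree of $f$.

Consequently $\nu_0$ factors through $S$, and $\nu_z$ factors through $S_b$.

(c) *Extension across $z=0$.* Over $\mathcal R[1/z]$, the completion along $p=0$ splits into its parts at $t=0$ and at $t=z$. On the first part, take the good extension that exists over $S$. On the second, take the regular extension that exists over $S_b$ by the remark in 2.6, pulled upstairs. Together they form a good extension of $\boldsymbol\nu$ over $\mathcal R[1/z]$.

By 2.4, a good extension exists over $\mathcal R$. Apply 2.5. The open and closed set $U$ contains the dense subset $\operatorname{Spec}\mathcal R[1/z]$, so it is everything. We obtain a $K$-torsor $\operatorname{Spec}\mathcal R'\to\operatorname{Spec}\mathcal R$ and an equivariant pair
$$\mathbf x\in Z(\mathcal R'),\qquad\boldsymbol\gamma\in H(\mathcal R'[[t]][1/p]),\qquad\boldsymbol\gamma\cdot\boldsymbol\nu=\phi_{\mathbf x}.$$

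We also need a bound independent of $S$. Choose $a=a(b)$ such that $t^aV[[t]]$ lies in the lattice of the regular extension over $S_b$. Then $(t-z)^aV$ lies in the vector bundle over $\mathcal R((u))$ attached to our good extension. Indeed, this inclusion can be checked on the completion along $t=z$. Hence
$$(t-z)^a\boldsymbol\gamma\ \text{ has entries in }\ \mathcal R'((t)). \tag{3.3.2}$$

(d) *The points are together.* The element $t-z$ is invertible in $(\mathcal R/z^j)((t))$. So $\boldsymbol\nu$ defines a point of $\mathcal C(\mathcal R/z^j)$. By 2.2(i), the pair $(\mathbf x,\boldsymbol\gamma)$ identifies $\operatorname{Spec}\mathcal R'/z^j$ with the pull-back of $\mathcal T$ to this point.

Let $Q_{1,i}$ be the image of $Q_1$ in $M((z))/z^iM[[z]]$. It is an $\mathcal R$-module, and each of its elements is killed by some $z^j$. By the definition of $\Theta$, the action of $\mathcal O(\mathcal C)$ on such an element through $\mathcal R/z^j$ is the coefficientwise action.

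So each coefficient of $b(z)m$ is killed by the kernel of $\mathcal O(\mathcal C)\to\mathcal R/z^j$ for some $j$. By criterion 2.6(b), it has type $\sigma$. This proves (i).

Now let $M$ have type $\sigma$. We have obtained maps
$$\mathcal R'\otimes_{\mathcal R}Q_{1,i}=\widetilde{Q_{1,i}}\to\widetilde M((z))/z^i\widetilde M[[z]] .$$
Their limit over $i$ is a $K$-equivariant $k((z))$-linear map
$$\iota:\mathcal R'\otimes_{\mathcal R}Q_1\to\widetilde M((z)).$$
It takes multiplication by functions of $\mathbf x$ to the action of $\mathcal O(Z)$. By (3.3.2), it takes multiplication by $(w-z)^a\boldsymbol\gamma(w)$ to the action of $(w-z)^a\gamma(w)$.

(e) *The field.* Expanding $(\mathbf x,\boldsymbol\gamma)$ at $t=0$ gives a $K$-equivariant homomorphism
$$\mathcal O(\mathcal T_S)\to\mathcal R'[1/z],\qquad f\mapsto f_0,$$
lying over $\nu_0$. On $\widetilde M_S=\mathcal O(\mathcal T_S)\otimes_{\mathcal O(S)}M_S$ define
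$$b(z)(f\otimes m)=\iota\big(f_0\otimes b(z)m\big).$$
This is well defined by the first formula in (3.3.1). It extends $b(z)$ and commutes with $K$ and $\mathcal O(Z)$.

Both $(w-z)^a\,b(z)\gamma(w)(f\otimes m)$ and $(w-z)^a\,\gamma(w)b(z)(f\otimes m)$ equal
$$\iota\big((w-z)^a\boldsymbol\gamma(w)f_0\otimes b(z)m\big).$$
So the field is local with $\gamma$, of order $a$. By (3.2.1), the fields obtained for different $S$ agree. Since $a$ does not depend on $S$, they define the required field on $\widetilde M$. $\square$

**3.4 Theorem.** *For a framed vertex algebra $A$, the functor $\Gamma$ is an equivalence from $A_{\mathcal{LS}_\sigma}$-modules to $B$-modules of type $\sigma$.*

*Proof.* By 2.6, $\Gamma(N)$ has type $\sigma$.

(a) A morphism of $B$-modules $\Gamma(N_1)\to\Gamma(N_2)$ extends uniquely to a $K$-equivariant $\mathcal O(\mathcal T)$-linear map $f:N_1\to N_2$. Apply (3.2.1) to $fb(z)-b(z)f$. It shows that $f$ commutes with $B$. By 3.1(ii), $f$ is a morphism of $A_\phi$-modules. So $\Gamma$ is fully faithful.

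(b) Let $M$ have type $\sigma$, and extend the fields $b(z)$ to $\widetilde M$ by 3.3. By (3.2.1), the extensions are unique, depend linearly on $b$, and send $1$ to the identity.

If $(z_1-z_2)^j[b_1(z_1),b_2(z_2)]$ vanishes on $M$, then it vanishes on $\widetilde M$, again by (3.2.1). So the extended fields are pairwise local, and their $n$-th products are local with $\gamma$.

Finally, apply (3.2.1) to the differences
$$b_1(z)_{(n)}b_2(z)-(b_{1(n)}b_2)(z),\qquad \nu(z)-\gamma(z)^{-1}\cdot\phi(z).$$
The vanishing of the first shows that $\widetilde M$ is a $B$-module. The vanishing of the second shows that this structure induces the given $\mathcal O(\mathcal C)$-action. By 3.2, $\widetilde M$ is an $A_{\mathcal{LS}_\sigma}$-module, and $\Gamma(\widetilde M)=M$. $\square$

## §4 The chiral Hecke algebra

**4.1** Now $H=G^\vee$. Let $Gr$ be the affine Grassmannian of $G$. Let $\mathcal F$ be the critically twisted right $\mathcal D$-module on $Gr$ that corresponds to $\mathcal O(H)$ under the Satake equivalence. Fusion makes $\mathcal F$ a chiral algebra with an $H$-action.

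Our assumption on $c$ means that $\ell=\mathrm{crit}-c$ is positive definite and is the level of a factorizable super line bundle $\lambda$ on $Gr$. Its inverse $\lambda^{-1}$ is ample. The chiral Hecke algebras are
$$\mathcal H^{\mathrm{crit}}=\Gamma(Gr,\mathcal F),\qquad\mathcal H^c=\Gamma(Gr,\mathcal F\otimes\lambda^{-1});$$
see [S]. Their $H$-invariants are the Kac–Moody vertex algebras $\mathbb V^{\mathrm{crit}}$ and $\mathbb V^c$.

We use the following known results.

(a) *Birth of opers* ([BD2] 5.4.8, 5.5 and [R1]; see [ABC] §5 for reductive $G$ and compatibility with fusion). The center $\mathfrak z$ of $\mathbb V^{\mathrm{crit}}$ is the ring of functions on $H$-opers on the disc. Let $\operatorname{Spec}P\to\operatorname{Spec}\mathfrak z$ be the tautological $H$-torsor, where the oper connection makes $P$ a differential ring. Then
$$\mathcal H^{\mathrm{crit}}\cong\mathbb V^{\mathrm{crit}}\otimes_{\mathfrak z}P$$
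as vertex algebras with an $H$-action.

(b) *Borel–Weil* ([Ku], and [Ro] §7 for the factorization structure). Put $L=\varinjlim H^0(Y,\lambda^{-1})^*$, where $Y$ runs over closed subschemes of finite type in $Gr$. The factorization of $\lambda$ makes $L$ a vertex algebra. It is a direct sum over the components of $Gr$. The summand for a component is the irreducible integrable module of level $\ell$ with highest weight $\ell(\mu)$, where $\mu$ is the minuscule coweight of that component.

**4.2 Proposition.** *The center of $L$ is $k$. The algebra $\mathcal H^c\otimes L$ has a frame for which $\nu$ is the tautological oper over $\mathfrak z$. Here $\mathfrak z\subset\mathbb V^{\mathrm{crit}}$ maps to $\mathbb V^c\otimes L$ by the diagonal action.*

*Proof.* A central vector of $L$ is $\mathfrak g(O)$-invariant. Since $\ell$ is non-degenerate, 4.1(b) shows that it is a multiple of the vacuum.

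Dualizing the evaluation of sections of $\lambda^{-1}$ gives a map $\lambda\to\mathcal O\otimes L$ on each $Y$. This construction works over the Beilinson–Drinfeld Grassmannians. It is compatible with factorization, units and the loop group action.

Tensor this map with $\mathcal F\otimes\lambda^{-1}$ and take sections. We get an $H$-equivariant homomorphism of vertex algebras
$$\mathcal H^{\mathrm{crit}}\to\mathcal H^c\otimes L,$$
which restricts to the diagonal map on $\mathbb V^{\mathrm{crit}}$.

The normal form of opers trivializes the torsor $\operatorname{Spec}P$. So we have an equivariant ring map $\mathcal O(H)\to P$, and it extends to a map of differential rings $J\to P$. The composition
$$J\to P\subset\mathcal H^{\mathrm{crit}}\to\mathcal H^c\otimes L$$
is the frame. $\square$

Thus a $\mathfrak g(F)^c$-module $M$ has type $\sigma$ in the sense of the introduction exactly when the $\mathbb V^c\otimes L$-module $M\otimes L$ has type $\sigma$ in the sense of 2.6. This is a condition on supports, so it is stable under subquotients, extensions and direct sums.

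**4.3 Theorem.** *The functor $\Gamma$ is an equivalence from $\mathcal H^c_{\mathcal{LS}_\sigma}$-modules to smooth $\mathfrak g(F)^c$-modules of type $\sigma$.*

*Proof.* Put $A=\mathcal H^c\otimes L$. Then $B=\mathbb V^c\otimes L$ and $A_\phi=\mathcal H^c_\phi\otimes L$.

(a) For an $L$-module $X$, let $X^0$ be the space of vectors killed by all non-negative modes of $L$. Since the center of $L$ is $k$, we have $(N\otimes L)^0=N\otimes1$ for any vector space $N$. This subspace generates $N\otimes L$ over $L$. So every $L$-linear map $N_1\otimes L\to N_2\otimes L$ has the form $f\otimes1$.

Hence tensoring with $L$ is fully faithful, both on $\mathcal H^c_{\mathcal{LS}_\sigma}$-modules and on $\mathbb V^c$-modules. It also commutes with $\Gamma$. By 3.4 and 4.2, $\Gamma$ is fully faithful and takes values in modules of type $\sigma$.

(b) Let $M$ have type $\sigma$. By 3.4, $M\otimes L=\Gamma(X)$ for an $A_{\mathcal{LS}_\sigma}$-module $X$. The actions of $\mathcal H^c_\phi$ and $K$ commute with $L$. So $X^0$ is an $\mathcal H^c_{\mathcal{LS}_\sigma}$-module, and
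$$\Gamma(X^0)=(M\otimes L)^0=M. \qquad\square$$

**4.4 Corollary.** *(i) For every local system $\phi$ over $k$, the functor $N\mapsto N^{\operatorname{Aut}\phi}$ from $\operatorname{Aut}\phi$-equivariant $\mathcal H^c_\phi$-modules to $\mathfrak g(F)^c$-modules is fully faithful. Non-zero modules obtained from non-isomorphic $\phi$ are non-isomorphic.*

*(ii) Let $E$ be a smooth $\mathfrak g(O)$-module. If all opers in the support of the induced module $\operatorname{Ind}^{\mathrm{crit}}E$ have type $\sigma$, then $\operatorname{Ind}^cE$ has type $\sigma$.*

*Proof.* (i) Write $\phi=\phi_x$ with $x\in Z(k)$. By 2.2(i), $\operatorname{Aut}\phi$ is the stabilizer $K_x$. The functor
$$N\mapsto(\mathcal O(K)\otimes N)^{K_x}$$
is the direct image along the immersion $K/K_x\hookrightarrow\mathfrak k$ of the orbit. It takes values in $\mathcal H^c_{\mathcal{LS}_\sigma}$-modules. It is fully faithful, because restriction to the orbit recovers $N$.

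The $K$-invariants of this direct image are $N^{K_x}$. If $N\ne0$, its support is the closure of the orbit, which determines the orbit. Now apply 4.3, and note that a non-zero module has at most one type.

(ii) Under the diagonal action, $E\otimes1$ generates a quotient of $\operatorname{Ind}^{\mathrm{crit}}E$. So its vectors have type $\sigma$. They generate $(\operatorname{Ind}^cE)\otimes L$ over $\mathbb V^c\otimes L$, and 3.3(i) applies. $\square$

**4.5 Examples.** Let $G$ be semisimple and simply connected, and let $E$ be a module over $\mathfrak g_n=\mathfrak g[t]/t^{n+1}$.

The coordinates $v_i$ of the normal form of opers generate $\mathfrak z$. They have conformal weights $d_i$, and their symbols are basic invariant polynomials of degree $d_i$. The mode of $v_i$ of degree $j$ is a sum of normally ordered products of at most $d_i$ current modes, of total degree $j$. So it kills $E\subset\operatorname{Ind}^{\mathrm{crit}}E$ if $j>nd_i$. For $nd_i-n\le j\le nd_i$, only modes from $\mathfrak g(O)$ contribute, so it acts by a central element of $U(\mathfrak g_n)$; cf. [FFT].

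After a gauge transformation by a power of $t^{\rho}$, the oper has a pole of order $n+1$, and these central elements determine its polar part. Suppose that the center of $U(\mathfrak g_n)$ acts on $E$ by a character. Then this polar part is constant on the support of $E$.

The polar part determines the type if $n=0$. It also does so if $n>0$ and the leading coefficient is regular semisimple, by the diagonalization in 2.3. In both cases $\operatorname{Ind}^cE$ has a type, by 4.4(ii). So the theorem applies to Verma modules, to their irregular analogues with regular semisimple leading coefficient, and to all subquotients of these.

Now let $n>0$, and let $k_1$ be an algebraic closure of the fraction field of the center of $U(\mathfrak g_n)$. Let $E$ be the base change of $U(\mathfrak g_n)$ from its center to $k_1$. The leading coefficient is then generic, so $\operatorname{Ind}^cE$ has a type over $k_1$. It contains $\operatorname{Ind}^cU(\mathfrak g_n)$.

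Every finitely generated smooth module is a quotient of a finite sum of copies of $\operatorname{Ind}^cU(\mathfrak g_n)$ for some $n$. So it is a subquotient of some $\Gamma(N)$ defined over an extension of $k$. This is a weak form of the third assertion in [B], that every module is assembled from twisted ones.

**4.6** For a torus, [B] 4.4 defines a module over the whole family $\mathcal H^c_{\mathcal{LS}}$ as an $H(F)$-equivariant $\mathcal O^!$-module on $\mathcal C$ with a chiral action. This definition cannot be used for any other group.

**Proposition.** *If $H$ is not a torus, then every $H(F)$-equivariant $\mathcal O^!$-module $N$ on $\mathcal C$ is zero.*

*Proof.* Let $(e_+,h,e_-)$ be the $\mathfrak{sl}_2$-triple of a root. Each triple $(e_+t^j,h,e_-t^{-j})$ integrates to a homomorphism $SL_2\to H(F)$, so it acts on $N$ locally finitely.

An eigenvector of $h$ is fixed by a congruence subgroup. So it is killed by $e_+t^j$ and $e_-t^j$ for $j\gg0$. It is thus a highest vector for one of our triples and a lowest vector for another, and its weight is $0$. Hence $h$ acts by zero. So does every $e_\pm t^j$, and so does $ht=[e_+t,e_-]$.

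Let $f\in\mathcal O(\mathcal C)$ be the coefficient of $t^0$ in $\operatorname{tr}(h\nu)$. The infinitesimal gauge transformation $ht$ changes $\nu$ by $[ht,\nu]-h$. So the commutator of $ht$ with $f$ acts on $N$ as the non-zero scalar $\pm\operatorname{tr}h^2$. Since $ht$ acts by zero, $N=0$. $\square$

## References

[ABC] D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. Færgeman, D. Gaitsgory, K. Lin, S. Raskin, N. Rozenblyum. Proof of the geometric Langlands conjecture II: Kac–Moody localization and the FLE. arXiv:2405.03648.

[B] A. Beilinson. Langlands parameters for Heisenberg modules. arXiv:math/0204020.

[BD1] A. Beilinson, V. Drinfeld. Chiral algebras. AMS, 2004.

[BD2] A. Beilinson, V. Drinfeld. Quantization of Hitchin's integrable system and Hecke eigensheaves. Preprint.

[Bo] E. Bogdanova. Local systems with restricted variation on the formal punctured disc via factorization. arXiv:2411.05297.

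[BV] D. Babbitt, V. Varadarajan. Formal reduction theory of meromorphic differential equations: a group theoretic view. Pacific J. Math. 109 (1983), 1–80.

[FFT] B. Feigin, E. Frenkel, V. Toledano Laredo. Gaudin models with irregular singularities. Adv. Math. 223 (2010), 873–948.

[FG] E. Frenkel, D. Gaitsgory. Local geometric Langlands correspondence and affine Kac–Moody algebras. arXiv:math/0508382.

[FL] B. Feigin, S. Lentner. Twisted vertex algebra modules for irregular connections: a case study. arXiv:2411.16272.

[FM] I. Frenkel, F. Malikov. Kazhdan–Lusztig tensoring and Harish-Chandra categories. Preprint, 1997.

[I] T. Iwane. Connection-twisted modules and logarithmic twisted modules of vertex algebras. arXiv:2611.15148.

[Ku] S. Kumar. Kac–Moody groups, their flag varieties and representation theory. Birkhäuser, 2002.

[Li] H. Li. Local systems of vertex operators, vertex superalgebras and modules. J. Pure Appl. Algebra 109 (1996), 143–195.

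[M] R. McRae. Twisted modules and $G$-equivariantization in logarithmic conformal field theory. Comm. Math. Phys. 383 (2021), 1939–2019.

[R1] S. Raskin. A geometric proof of the Feigin–Frenkel theorem. arXiv:1106.3112.

[R2] S. Raskin. On the notion of spectral decomposition in local geometric Langlands. arXiv:1511.01378.

[Ro] N. Rozenblyum. Connections on moduli spaces and infinitesimal Hecke modifications. arXiv:2108.07745.

[S] I. Shapiro. The BRST reduction of the chiral Hecke algebra. arXiv:math/0609770.
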